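# Attaching handles to unduloids and nodoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pacard and Rosenberg constructed constant mean curvature surfaces of every positive genus with two ends asymptotic to nodoids with very small necks. We show that in every genus $m\ge2$ the ends can be asymptotic to any prescribed Delaunay surface of neck radius less than $1/2$. This includes every unduloid other than the cylinder. In genus one we obtain unduloid ends of every small necksize. We also prove the conjecture of Pacard and Rosenberg on chains of spheres, in a stronger form that requires no symmetry.

## 1. Results

CMC means mean curvature $1$, normalized as for the unit sphere. For $\omega\le\frac14$, $\omega\ne0$, the Delaunay surface $\mathfrak D_\omega$ is parametrized by $(\rho(s)e^{i\theta},\eta(s))$, where
$$\dot\eta=\rho^2+\omega,\qquad \dot\rho^2+\dot\eta^2=\rho^2,\qquad \ddot\rho=\rho-2\rho\dot\eta .$$
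It is a nodoid for $\omega<0$, an unduloid for $0<\omega<\frac14$, and the cylinder for $\omega=\frac14$. Its neck radius is $\frac12|1-\sqrt{1-4\omega}|$.

**Previous results.** A properly embedded CMC surface of finite genus with two ends is a Delaunay surface [KKS]. Examples of positive genus must therefore have self-intersections.

- Kapouleas's construction from balanced graphs [K1] gives immersed two-ended examples of genus at least two. All its Delaunay pieces have small necks.
- Pacard and Rosenberg [PR] obtain, for each $m\ge1$ and $0<\tau<\tau_0(m)$, a dihedrally symmetric surface of genus $m$ with two ends asymptotic to $\mathfrak D_{-\tau}$. They replace one neck of the nodoid by $m+1$ necks on a regular polygon. In their introduction they conjecture that this can be done at any set $\mathfrak Z\subset\mathbb Z$ of necks.
- Twice-punctured CMC tori are constructed in [KKRS], where their completeness and asymptotics are left open.
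- The constructions in [MPP, BK, Kl] give embedded or Alexandrov embedded surfaces with at least three ends.

I know of no earlier two-ended example of positive genus whose Delaunay necksize is not small, and none of genus one with unduloid ends.

**Theorem 1.**

(a) *Let $\mathfrak D_\omega$ have neck radius less than $\frac12$, that is, $-\frac34<\omega<\frac14$ and $\omega\neq0$. For every $m\ge2$ there are infinitely many noncongruent properly immersed CMC surfaces of genus $m$ with exactly two ends, each exponentially asymptotic to a copy of $\mathfrak D_\omega$.*

(b) *For $m=1$, such a surface exists for every sufficiently small $\omega\ne0$ of either sign.*

For $\omega>0$ the ends are embedded. The value $-\frac34$ is the first bifurcation point of the nodoids [R].

The second theorem contains both the theorem and the conjecture of [PR]. For distinct $q_1,\dots,q_n\in\mathbb C$ put
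$$W_n(q)=\frac1{2n}\sum_i|q_i|^2-\frac1{n^2}\sum_{i<k}\log|q_i-q_k| .$$
Fix a finite group $\mathsf G\subset O(2)$, **possibly trivial**. Given an action of $\mathsf G$ on $\{1,\dots,n\}$, let $\mathcal C$ be the manifold of configurations with $q_{gi}=gq_i$. Call a compact set $K\subset\mathcal C$ of critical points *essential* if it is an isolated invariant set of $-\nabla W_n$ on $\mathcal C$ whose Conley index has nonzero reduced $\mathbb Z/2$-homology.

Nondegenerate critical points and nondegenerate critical circles are essential. So is the set of all minimizers: $W_n$ is proper, bounded below and real analytic, so its minimum is an isolated critical value. Thus for trivial $\mathsf G$ essential sets exist for every $n$.

**Theorem 2.** *Fix a finite list of essential sets. There is $\tau_0>0$ such that, for every $\tau\in(0,\tau_0)$ and every sequence $(K_j)_{j\in\mathbb Z}$ from the list, with $K_j\subset\mathbb C^{n_j}$, there is a properly immersed $\mathsf G$-invariant CMC surface with two ends and genus $\sum_j(n_j-1)\le\infty$ that has the following properties. The errors are uniform as $\tau\to0$.*

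1. *It is a chain of almost round unit spheres. Their centres $c_j$ lie within $o(\sqrt\tau)$ of the vertical axis, and $c_{j+1}-c_j=2e_3+o(1)$.*
2. *Spheres $j$ and $j+1$ are joined by $n_j$ almost catenoidal necks of radius $(1+o(1))\tau/n_j$. Their horizontal positions, divided by $\sqrt\tau$, form a configuration within $o(1)$ of $K_j$.*
3. *If $n_j=1$ for all large $j$, the upper end is exponentially asymptotic to $\mathfrak D_{-\tau}$. The analogous statement holds for the lower end.*
4. *If every $K_j$ is a nondegenerate critical point, each symmetry $j\mapsto j_0\pm j$ of the sequence is realized by a translation or by a reflection in a horizontal plane.*

Take $\mathsf G$ dihedral of order $2(m+1)$. On regular $(m+1)$-gons of radius $\varrho$ we have $W_{m+1}=\frac12\varrho^2-\frac m{2(m+1)}\log\varrho+\text{const}$, with a nondegenerate minimum at $\varrho^2=\frac m{2(m+1)}$. Using this polygon for $j\in\mathfrak Z$ and one neck otherwise proves the conjecture. The case $\mathfrak Z=\{0\}$ recovers the surfaces of [PR] with their full symmetry. Taking $n_j\in\{1,2\}$ gives every genus with a single $\tau_0$.

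**Method.** We solve the $H$-system on a Riemann surface obtained by opening nodes, and then make the Hopf differential vanish. Opening nodes follows Traizet [T]. Obtaining conformality by varying the conformal structure goes back to Douglas and Courant. Substitute kernels, and the use of long Delaunay pieces to close periods, are due to Kapouleas [K1, K2]. Flux and torque are as in [KKS].

The device behind Theorem 1 is a *fork*: a sphere carrying two unduloid necks and one nodoid neck near the same pole. It lets a chain of spheres reverse direction.

## 2. Opening the nodes

### 2.1. The equation

Write $\mathbb R^3=\mathbb C\times\mathbb R$ and $X=(X^h,X^3)$. For a map from a Riemann surface put
$$\mathcal H(X)=d{*dX}-dX\times dX=d(*dX-X\times dX),\qquad \Phi=X_z\cdot X_z\,dz^2 .$$
The dot product is complex bilinear. In a holomorphic coordinate $s+i\theta$, the coefficient of $\mathcal H(X)$ is $\Delta X-2X_s\times X_\theta$. An immersion with $\mathcal H(X)=0$ and $\Phi=0$ is conformal and CMC. Since
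$$\partial_{\bar z}(X_z\cdot X_z)=\tfrac12\Delta X\cdot X_z, \tag{1}$$
$\Phi$ is holomorphic wherever $\mathcal H(X)=0$. Linearizing gives the following principle.

$(*)$ *Let $X$ be a conformal CMC immersion and let $\psi$ solve the linearized equation. Then $X_z\cdot\psi_z\,dz^2$ is holomorphic. If it vanishes, the normal part of $\psi$ is a Jacobi field. If that vanishes too, then $\psi=dX(V)$ for a conformal vector field $V$.*

Parametrize the unit sphere by
$$\sigma=\frac{(4z,\ |z|^2-4)}{|z|^2+4}=\big(z,-1+\tfrac12|z|^2\big)+O(|z|^3).$$
Near the north pole use $y=4/\bar z$, so that $\sigma=(y,1-\frac12|y|^2)+O(|y|^3)$.

The linearization $L\psi=d{*d\psi}-2d\sigma\times d\psi$ is elliptic and self-adjoint. The sphere has no nonzero holomorphic quadratic differentials, and its Jacobi fields come from translations. By $(*)$, the kernel $\mathcal Z$ of $L$ is spanned by the constants and the fields $d\sigma(V)$ with $V$ conformal. This is well known; see [CM].

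Fix a smooth bump function $\chi_0\ge0$ of $|x_3|$, supported near the equator, and put $\mathcal K=\{\chi_0Z\,dA:Z\in\mathcal Z\}$. The pairing of $\mathcal K$ with $\mathcal Z$ is nondegenerate. Hence
$$(\psi,\kappa)\longmapsto\big(L\psi-\kappa,\ \langle\psi,\cdot\rangle|_{\mathcal K}\big) \tag{2}$$
is an isomorphism $W^{2,3/2}(S^2)\times\mathcal K\to L^{3/2}(S^2)\times\mathcal K^*$.

### 2.2. The Riemann surface

Let $\Gamma$ be a connected directed graph, finite or infinite, of valence at most $\Lambda$. Multiple edges are allowed, but loops are not. An edge $e$ runs from $e_-$ to $e_+$. The symbol $\sum^\pm$ denotes the sum over edges $f\ne e$ with $f_\pm=e_\pm$.

Each edge carries parameters $p_e=(a_e,b_e,t_e,u_e,w_e)\in\mathbb C^4\times\mathbb R$, all bounded by $\Lambda$. We require the following to be at least $1/\Lambda$:

- $|t_e|$ and $|w_e|$;
- $|a_e-a_f|$ when $f\neq e$ and $f_+=e_+$;
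- $|b_e-b_f|$ when $f\neq e$ and $f_-=e_-$.

In applications $\Lambda$ is chosen so that these bounds hold with room to spare. Let $\varepsilon>0$ be small, $\ell=\log(1/\varepsilon)$ and $c=1/(10\Lambda)$. **Constants depend on $\Lambda$, but not otherwise on $\Gamma$.**

Take a sphere $S_v$ for each vertex $v$. For an edge $e$, use the holomorphic coordinates
$$\zeta=z-\varepsilon a_e\ \text{ on }S_{e_+},\qquad \xi=\overline{y-\varepsilon b_e}\ \text{ on }S_{e_-}.$$
Remove the *holes* $|\zeta|<\delta$ and $|\xi|<\delta$, where $\delta=\varepsilon^2|t_e|^{1/2}$, and glue by $\zeta\xi=\varepsilon^4t_e$. This gives a Riemann surface $\Sigma=\bigcup\Omega_v$, where $\Omega_v$ is $S_v$ minus its holes. Its genus is the first Betti number of $\Gamma$.

The *waist* $\gamma_e$ is the circle $|\zeta|=\delta$, oriented counterclockwise in $\zeta$. The *neck* is the annulus $|\zeta|,|\xi|\le c\varepsilon$. On $S_v$ we use the round metric, and $r$ denotes the distance to the nearest centre of a hole. Fix a radial cutoff $\chi$, equal to $1$ on $|z|\le\frac12$ and to $0$ on $|z|\ge1$.

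**Dependence on parameters.** For $p'$ in a small fixed $\ell^\infty$-ball about $p$, identify $\Sigma(p)$ with $\Sigma(p')$ by the diffeomorphism $\Psi$ given near each southern hole by
$$z\mapsto z+\chi(\zeta/c\varepsilon)\Big(\varepsilon(a_e'-a_e)+\big(\sqrt{t_e'/t_e}-1\big)\zeta\Big). \tag{3}$$
Near northern holes use the same formula in $\bar y,\bar b_e,\xi$. The map $\Psi$ is conformal near the waists and is the identity off the necks. Derivatives in the parameters are always taken after pulling back by $\Psi$.

A *weight* is a positive function $\mu$ on the vertices, bounded above and away from zero, with $\mu_v\le2\mu_{v'}$ for adjacent $v,v'$. Put $\mu_e=\mu_{e_+}$. For a family indexed by vertices or edges, let $\|x\|_\mu=\sup_i\mu_i\|x_i\|$.

A $C^1$ map between such families is $\mathcal O(\nu)$ if it is bounded by $C\nu$ and its derivative has norm at most $C\nu$ with respect to every weight. Here $C$ is independent of the weight.

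### 2.3. The approximate solution

Let $R_e=(\varepsilon^3u_e,\varepsilon^2w_e)$ and
$$Y_v=\sigma+\chi(z)\sum_{e_+=v}R_e\log|z-\varepsilon a_e|-\chi(y)\sum_{e_-=v}R_e\log|y-\varepsilon b_e| .$$
Near the two holes of $e$, write
$$Y_{e_+}=C_e^++R_e\log|\zeta|+U^+_e(\zeta),\qquad Y_{e_-}=C^-_e-R_e\log|\xi|+U^-_e(\xi),$$
with constants $C_e^\pm$ and $U_e^\pm(0)=0$. On $\Omega_v$ define
$$X^0_v=Y_v+\sum_{e_+=v}\chi(\zeta/c\varepsilon)\,U_e^-(\xi)+\sum_{e_-=v}\chi(\xi/c\varepsilon)\,U_e^+(\zeta).$$
Near $\gamma_e$ the two definitions differ by a constant:
$$X^0_{e_-}-X^0_{e_+}=C_e^--C_e^+-R_e\log|\varepsilon^4t_e| . \tag{4}$$
So $dX^0$ is smooth on $\Sigma$. We claim that
$$|\nabla(X^0-\sigma)|+|\Delta(X^0-\sigma)|+|\mathcal H(X^0)|\le C\varepsilon^2/r . \tag{5}$$

Distinct holes are at distance at least $\varepsilon/C$. So on the disc of radius $2c\varepsilon$ we have $|\nabla U^\pm|\le C$ and $|\nabla^kU^\pm|\le C_k\varepsilon^{2-k}$ for $k\ge2$. The logarithmic terms have gradient $O(\varepsilon^2/r)$ and Laplacian $O(\varepsilon^2)$. The term $U^-(\varepsilon^4t/\zeta)$ has size $O(\varepsilon^4/r)$, gradient $O(\varepsilon^4/r^2)$ and Laplacian $O(\varepsilon^8/r^4)$. Cutting it off at $r\asymp\varepsilon$ adds $O(\varepsilon)$ to the Laplacian there. Since $r\ge\varepsilon^2/C$ and $\mathcal H(\sigma)=0$, (5) follows.

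The same bounds hold for parameter derivatives. Indeed $\partial_{p'}(\zeta'\circ\Psi)=O(|\zeta|)$, $\partial_{p'}d\Psi=O(1)$, $\partial_{p'}R_e=O(\varepsilon^2)$, and $\partial_{p'}U^\pm$ satisfies the bounds stated for $U^\pm$.

### 2.4. The linear problem

Let $\mathcal X$ be the space of families $\phi_v\in W^{2,3/2}(\Omega_v,\mathbb R^3)$ such that:

- the two traces of $d\phi$ agree on each waist;
- $\oint_{\gamma_e}*d\phi=0$ for every $e$;
- $\phi_v\perp\mathcal K$ for every $v$;
- the following norms are bounded in $v$:
$$\|\phi\|_v=\|\nabla^2\phi_v\|_{3/2}+\|r^{-1}\nabla\phi_v\|_{3/2}+\|\nabla\phi_v\|_6+\|\nabla\phi_v\|_{L^3(\partial\Omega_v)}+\|\phi_v\|_\infty .$$

The Hardy, Sobolev and trace inequalities give $\|\psi\|_v\le C\|\psi\|_{W^{2,3/2}(S_v)}$. The constant is independent of $\varepsilon$, because the trace inequality is scale invariant for these exponents.

**Lemma 3.** *The map $(\phi,\kappa)\mapsto(L\phi_v-\kappa_v)_v$ is an isomorphism from $\mathcal X\times\ell^\infty(\mathcal K)$ onto $\ell^\infty(L^{3/2}(\Omega_v))$. Its inverse is bounded by $C$ with respect to every weight.*

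*Proof.* Suppose $\oint*d\phi_v=0$ on each boundary circle. Then there is a unique decomposition
$$\phi_v=\psi_v+\sum_Dh_D ,$$
with the sum over the holes of $S_v$. Here $\psi_v\in W^{2,3/2}(S_v)$ is harmonic in the holes, and $h_D$ is harmonic on $S_v\setminus\overline D$ with mean zero on $\partial D$. To obtain it, solve $d{*d\psi_v}=1_{\Omega_v}d{*d\phi_v}$ on the sphere. Then take the Laurent decomposition of the harmonic function $\phi_v-\psi_v$, which has no logarithmic terms.

Put $g_D=\psi_v+\sum_{E\ne D}h_E$, which is harmonic in $D$. Let $D'$ be the hole glued to $D$. In the coordinate of $D$, the function $h_D-g_{D'}$ is harmonic outside the waist, including at infinity, and $h_{D'}-g_D$ is harmonic inside. The traces of $d\phi$ agree exactly when these two functions patch, up to a constant, to a harmonic function on the sphere. So the matching condition is
$$h_D=g_{D'}-g_{D'}(0)\quad\text{for every hole }D. \tag{6}$$

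Regard $h_D$ as a harmonic function on $D'$, with coordinate $\xi$ say, and put
$$|h_D|=\|\nabla^2h_D\|_{L^{3/2}(D')}+\big\||\xi|^{-1}\nabla h_D\big\|_{L^{3/2}(D')}.$$
Write $h_D=\delta^{2/3}\hat h(\xi/\delta)$. This rescaling preserves $|h_D|$ and the four derivative norms above. On $S_v$, at distance $d\ge2\delta$ from the centre of $D$, it gives
$$|\nabla^kh_D|\le C\delta^{5/3}d^{-1-k}|h_D| .$$
It follows that
$$\|h_D\|_v\le C|h_D|,\qquad \|h_D\|_\infty+\|\nabla h_D\|_{L^{3/2}(\Omega_v)}\le C\varepsilon|h_D|, \tag{7}$$
and that the restriction of $h_D$ to any other hole of $S_v$ has seminorm $|\cdot|$ at most $C\varepsilon|h_D|$. A Neumann series therefore solves (6) uniquely as $h=h[\psi]$, with $\|h\|_\mu\le C\|\psi\|_\mu$.

In (2), replace $L$ by the operator whose first-order term is switched off in the holes. By Hölder's inequality this is a perturbation of norm $O(\varepsilon^2)$. The perturbed map restricts to an isomorphism from the pairs $(\psi,\kappa)$ with $\psi$ harmonic in the holes onto $L^{3/2}(\Omega_v)\times\mathcal K^*$. By (7), adding $\sum h_D[\psi]$ to $\psi$ changes this isomorphism by $O(\varepsilon)$ with respect to every weight. ∎

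### 2.5. The nonlinear problem

**Proposition 4.** *In a ball of fixed radius there is a unique $(\phi,\kappa)\in\mathcal X\times\ell^\infty(\mathcal K)$ such that $X=X^0+\phi$ satisfies $\mathcal H(X_v)=\kappa_v$ for all $v$. Moreover $(\phi,\kappa)=\mathcal O(\varepsilon^2)$.*

*Proof.* The equation is
$$L\phi-\kappa=-\mathcal H(X^0)+2\,d(X^0-\sigma)\times d\phi+d\phi\times d\phi. \tag{8}$$
By (5), the three terms on the right have $L^{3/2}(\Omega_v)$-norms at most $C\varepsilon^2$, $C\varepsilon^2\|\phi\|_v$ and $C\|\phi\|_v^2$. Lemma 3 and the contraction principle give a unique small solution, of size $O(\varepsilon^2)$.

Pullback by $\Psi$ identifies the spaces $\mathcal X$, with uniformly equivalent norms, and the equation becomes smooth in $p'$. The Hodge star changes only where $r\asymp\varepsilon$. Thus the $p'$-derivative of the equation on $\Omega_v$ is bounded pointwise by
$$C\big(\varepsilon^2/r+|\nabla^2\phi|+r^{-1}|\nabla\phi|\big),$$
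which is $O(\varepsilon^2)$ in $L^{3/2}$. It involves only edges within distance two of $v$. The implicit function theorem and the weighted bounds of Lemma 3 give the derivative estimate. ∎

By elliptic regularity $dX$ is smooth on $\Sigma$. Define the constant *jump*, the *flux* and three *Hopf periods* of an edge by
$$J_e=(X_{e_-}-X_{e_+})|_{\gamma_e},\qquad F_e=\frac1{2\pi}\oint_{\gamma_e}(*dX-X\times dX),$$
$$Q_e^+=\oint X_\zeta\cdot X_\zeta\,\frac{d\zeta}{2\pi i},\qquad Q_e^-=\oint X_\xi\cdot X_\xi\,\frac{d\xi}{2\pi i},\qquad Q^0_e=\oint X_\zeta\cdot X_\zeta\,\frac{\zeta\,d\zeta}{2\pi i}.$$
The last three integrals run over the waist, counterclockwise in the variable of integration. Write $Q_e=0$ if all three vanish. Put
$$G_e^+=a_e+{\sum}^+\frac{w_f}{\bar a_e-\bar a_f},\qquad G_e^-=b_e+{\sum}^-\frac{w_f}{\bar b_e-\bar b_f}.$$

**Proposition 5.** *Up to errors $\mathcal O(1/\ell)$,*
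$$\begin{gathered}
\varepsilon^{-3}F_e^h=u_e,\qquad \varepsilon^{-2}F_e^3=w_e,\qquad \varepsilon^{-4}Q_e^0=\tfrac14w_e^2-t_e,\\
2\varepsilon^{-3}\overline{Q_e^+}=w_eG_e^++u_e,\qquad 2\varepsilon^{-3}Q_e^-=w_eG_e^--u_e,\\
\varepsilon^{-1}J_e^h=b_e-a_e,\qquad \frac{J_e^3-2}{\varepsilon^2\ell}=4w_e+{\sum}^+w_f+{\sum}^-w_f .
\end{gathered} \tag{9}$$

*Proof.* We have
$$C_e^+=(\varepsilon a_e,-1)-\ell{\sum}^+R_f+\mathcal O(\varepsilon^2),\qquad C_e^-=(\varepsilon b_e,1)+\ell{\sum}^-R_f+\mathcal O(\varepsilon^2).$$
The last line of (9) follows from (4) and $\phi=\mathcal O(\varepsilon^2)$.

Let $T^+=\partial_\zeta U_e^+(0)$ and $T^-=\partial_\xi U_e^-(0)$. In Cartesian components,
$$T^+=\tfrac12\big(1,-i,\varepsilon\overline{G_e^+}\big)+\mathcal O(\varepsilon^2),\qquad T^-=\tfrac12\big(1,i,-\varepsilon G_e^-\big)+\mathcal O(\varepsilon^2).$$
On the waist,
$$X_\zeta=T^++\frac{R_e}{2\zeta}-\frac{\varepsilon^4t_e}{\zeta^2}T^-+\mathcal O(\varepsilon^{4/3}).$$
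The error is measured in $L^3$ for the normalized measure on the circle: $U^\pm$ contribute $\mathcal O(\varepsilon^2)$, and $\phi$ contributes $\mathcal O(\delta^{-1/3}\varepsilon^2)$. The main terms are bounded, so taking residues gives
$$F_e=R_e+\mathcal O(\varepsilon^{10/3}),\qquad Q_e^\pm=\pm T^\pm\cdot R_e+\mathcal O(\varepsilon^{10/3}),$$
$$Q_e^0=\tfrac14R_e\cdot R_e-2\varepsilon^4t_e\,T^+\cdot T^-+\mathcal O(\varepsilon^{16/3}).$$
For $F_e$ we used that $X(\gamma_e)$ has length $O(\varepsilon^2)$, so $\oint X\times dX=\mathcal O(\varepsilon^4)$. Substituting $T^\pm$ proves (9). ∎

**Symmetries.** Consider an isometry in $O(2)\times\mathbb Z_2$ together with an automorphism of $\Gamma$, which must reverse all edges if the isometry reverses $e_3$. It acts on the parameters as follows.

- A rotation multiplies $a,b,u$ by $e^{i\theta}$.
- Conjugation conjugates $a,b,t,u$.
- The reflection $x_3\mapsto-x_3$ sends $(a,b,t,u,w)$ to $(b,a,\bar t,-u,w)$. It exchanges $\overline{Q^+}$ with $Q^-$ and changes the signs of $F^h$ and $J^h$.

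All our choices are equivariant. By uniqueness, so is $p\mapsto X$.

## 3. The reduced equations

**Proposition 6.** *Suppose that $Q_e=0$ for all $e$, that*
$$\sum_{e_+=v}F_e=\sum_{e_-=v}F_e\quad\text{for all }v, \tag{10}$$
*and that $J_e=c_{e_+}-c_{e_-}$ for some points $c_v\in\mathbb R^3$. Then the maps $c_v+X_v$ define a conformal CMC immersion of $\Sigma$.*

*Proof.* The maps patch smoothly by the hypothesis on $J$.

*The forms $\kappa_v$ vanish.* Stokes' theorem and (10) give $\int\kappa_v=0$. Near a hole, a holomorphic vector field $V$ on $S_v$ is a combination of $\partial_\zeta$, $\zeta\partial_\zeta$ and $\zeta^2\partial_\zeta=-\varepsilon^4t_e\partial_\xi$. Hence $Q=0$ gives $\oint_{\partial\Omega_v}\iota_V\Phi=0$. By (1) and Stokes' theorem, $\int\kappa_v\cdot dX(V)=0$. On the support of $\chi_0$ we have $dX=d\sigma+O(\varepsilon^2)$ in $L^6$. Writing $\kappa_v=\chi_0Z\,dA$, we obtain $\int\chi_0|Z|^2\le C\varepsilon^2\|Z\|^2$. So $\kappa_v=0$.

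*The map is conformal.* Now $\Phi$ is holomorphic on $\Sigma$. On a neck, write $\Phi=\sum_k\varphi_k\zeta^k(d\zeta/\zeta)^2$. The condition $Q_e=0$ says $\varphi_{-1}=\varphi_0=\varphi_1=0$. Let $M<\infty$ be the supremum, over all waists, of the mean of $|\sum\varphi_k\zeta^k|$. Then $|\varphi_k|\delta^k\le M$.

For a hole $D$ of $S_v$, the terms with $k\le-2$ in its coordinate define a holomorphic quadratic differential $\Phi_D$ on $S_v\setminus\overline D$. The difference $\Phi-\sum_D\Phi_D$ extends holomorphically to $S_v$, so it vanishes. At distance $d\ge2\delta$ from the centre of $D$ we have $|\Phi_D|\le CM\delta^2d^{-4}$. Therefore $|\sum\varphi_k\zeta^k|\le C\varepsilon^2M$ on both boundary circles of every neck. The maximum principle gives $M\le C\varepsilon^2M$, so $\Phi=0$.

*The map is an immersion.* Let $B$ be a coordinate disc of radius comparable to $r$, which may cross a waist. Equation (8) gives $\|\Delta\phi\|_{L^3(B)}\le C\varepsilon^2r^{-1/3}$. Together with the $L^6$ bound on $\nabla\phi$, interior estimates give
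$$|\nabla\phi|\le C\varepsilon^2r^{-1/3}\le C\varepsilon^{4/3}.$$
So $\nabla(X-\sigma)=O(\varepsilon)$ off the necks. On $\delta\le|\zeta|\le c\varepsilon$,
$$\nabla\Big(X-\big(\zeta+\bar\xi,\ \varepsilon^2w_e\log|\zeta|\big)\Big)=O(\varepsilon). \tag{11}$$
Since $\bar\xi$ is antiholomorphic in $\zeta$, this gives $\partial_\zeta X^h=1+O(\varepsilon)$. The other half of the neck is treated in the same way. Thus $dX$ never vanishes. ∎

By (9), $t_e=w_e^2/4+o(1)$, so (11) describes an almost catenoidal neck of radius $(1+o(1))\varepsilon^2|w_e|$. Also $|X_v-\sigma|\le C\varepsilon^2\ell$.

We always normalize equations by the factors in (9). The *model* of a system is obtained by dropping the errors.

**Lemma 7.** *Partition the edges into blocks of bounded diameter. Let $\mathcal F_0(x,q)=(f_i(x_i,q_i))_i$ have one component per block, with the $f_i$ taken from a finite list of smooth finite-dimensional maps. Suppose $f_i(\cdot,q_i)$ has a nondegenerate zero $x_i^0(q_i)$, depending smoothly on $q_i$ near a compact set. Let $\mathcal F=\mathcal F_0+\mathcal O(1/\ell)$.*

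*Then $\mathcal F(\cdot,q)$ has a unique zero $x(q)$ in a ball of fixed radius about $x^0(q)$, and $x=x^0+\mathcal O(1/\ell)$. In that ball, for every weight,*
$$\|x-x'\|_\mu\le C\|\mathcal F(x,q)-\mathcal F(x',q)\|_\mu .$$

*Proof.* On a small ball, the map $x\mapsto x-D_x\mathcal F_0(x^0,q)^{-1}\mathcal F(x,q)$ has Lipschitz constant at most $\frac12$ for every weight. It moves $x^0$ by $O(1/\ell)$. Apply the contraction principle and differentiate the equation. ∎

**Lemma 8 (ends).** *In the situation of Proposition 6, suppose $\Gamma$ contains an incoming or outgoing directed ray of vertices of valence two, along which $F_e=\varepsilon^2w_*e_3$ with $w_*=\pm1$. Then the corresponding end converges exponentially, with all derivatives, to a translate of $\mathfrak D_{\varepsilon^2w_*}$.*

*Proof.* By reflection, assume the ray is outgoing. Number its vertices $0,1,2,\dots$, and let edge $j$ run from $j$ to $j+1$.

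On the path graph $\mathbb Z$, let $\mathcal F=0$ be the system $F_e=\varepsilon^2w_*e_3$, $Q_e=0$. Its model has the unique zero
$$a=b=u=0,\qquad w=w_*,\qquad t=\tfrac14,$$
which is nondegenerate. Lemma 7 gives a solution $p^*$. By uniqueness it is invariant under shifts and under $O(2)$. It therefore defines a CMC surface of revolution. In the parametrization of §1 the flux is $(\dot\eta-\rho^2)e_3$, so this surface is $\mathfrak D_{\varepsilon^2w_*}$.

Define parameters on $\mathbb Z$ by $\tilde p_j=p_j$ for $j\ge0$ and $\tilde p_j=p_j^*$ for $j<0$. By (9), $\tilde p=p^*+o(1)$. Let $(\tilde\phi,\tilde\kappa)$ be the corresponding solution from Proposition 4. For $j\ge1$, the domains $\Omega_j$ and the maps $X_j^0$ are the same for the two graphs.

Multiply $\phi-\tilde\phi$ by $1-\chi(z)$ on $\Omega_1$, and extend it and $\kappa-\tilde\kappa$ by zero to $j\le0$. Call the result $(\phi',\kappa')$. Then $\phi'$ belongs to the space $\mathcal X$ of the path graph. By (8), $L\phi'-\kappa'$ is bounded on $\Omega_1$ and has norm at most $C\varepsilon^2\|\phi'\|_j$ on every other $\Omega_j$.

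Apply Lemma 3 with $\mu_j=\min(2^{\max(j,0)},N)$ and let $N\to\infty$. This gives $\|\phi-\tilde\phi\|_j\le C2^{-j}$. Consequently $|\mathcal F(\tilde p)_j|\le C_\varepsilon2^{-j}$ for $j\ge0$. Lemma 7, with the same weights, gives $|\tilde p_j-p_j^*|\le C_\varepsilon2^{-j}$.

By the derivative bounds in Propositions 4 and 5, the maps $X_j\circ\Psi$ and the jumps $J_j$ converge at the same rate to those of $p^*$. Hence $c_j-jJ^*$ converges exponentially. Elliptic regularity gives convergence of all derivatives. ∎

## 4. Proof of Theorem 2

Let $\varepsilon^2=\tau$. The graph has vertex set $\mathbb Z$ and a set $E_j$ of $n_j$ edges from $j$ to $j+1$. Write $a_e=q_e-d_e$ and $b_e=q_e+d_e$, and let $q^j=(q_e)_{e\in E_j}$.

Choose a compact isolating neighbourhood $N_j\subset\mathcal C$ of $K_j$, depending only on $K_j$. Let $q^j$ vary in a fixed compact connected smooth domain of the full configuration space that contains $N_j$ in its interior.

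### Step 1: all equations but one

Consider the system
$$\sum_{e\in E_j}F_e=-\varepsilon^2e_3,\qquad J_e\text{ independent of }e\in E_j,\qquad Q_e^0=0,\qquad \overline{Q_e^+}=Q_e^- . \tag{12}$$
By (9), its model on $E_j$ is
$$\sum w_e=-1,\qquad w_e\text{ and }d_e\text{ independent of }e,\qquad t_e=\tfrac14w_e^2,$$
$$\sum u_e=0,\qquad 2u_e=w_e(G_e^--G_e^+).$$
The first line gives $w_e=-1/n_j$, determines $t_e$, and gives $d_e=d$. Then $G_e^--G_e^+=2d$, so the second line gives $d=0$ and $u_e=0$. The same elimination shows that the linearized system, which has $7n_j$ real equations and unknowns, is invertible.

Lemma 7 solves (12) as $p=p(q)$. Put $c_0=0$ and $c_{j+1}=c_j+J_e$ for $e\in E_j$. We obtain a smooth map on $\Sigma$, still denoted $X$. By Proposition 6 it remains to solve $\mathcal G=0$, where
$$\mathcal G^j(q):=\big(-2\varepsilon^{-3}Q_e^-\big)_{e\in E_j}=\nabla W_{n_j}(q^j)+\mathcal O(1/\ell). \tag{13}$$
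At $\mathsf G$-symmetric configurations, $\mathcal G$ is tangent to the symmetric configurations.

If all $K_j$ are nondegenerate points, Lemma 7 solves $\mathcal G=0$ uniquely, and uniqueness gives assertion 4. In general each cluster may be free to rotate, and we need a variational argument.

### Step 2: $\mathcal G$ is a gradient

Let $S\subset\mathbb Z$ be finite, and freeze $q^j\in K_j$ for $j\notin S$. We claim that $\sum_{j\in S}\langle\mathcal G^j,dq^j\rangle$ is exact.

Let $\Gamma_j$ be the counterclockwise circle $|z|=1$ in $S_j$, and let $\Sigma_k$ be the part of $\Sigma$ between $\Gamma_{-k}$ and $\Gamma_k$. Put
$$P_j=\oint_{\Gamma_j}\big(*dX-\tfrac23X\times dX\big),$$
$$\mathcal E_k=\int_{\Sigma_k}\Big(\tfrac12|dX|^2dA+\tfrac13X\cdot(dX\times dX)\Big)-c_k\cdot P_k+c_{-k}\cdot P_{-k}.$$
The vector $P_j$ is unchanged when $X$ is translated. We differentiate $\mathcal E_k$ along a variation $\dot q$ supported in $S$. Both the map and the conformal structure vary.

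The variation of the map contributes to the integral
$$-\int_{\Sigma_k}\dot X\cdot\kappa+\oint_{\partial\Sigma_k}\dot X\cdot\big(*dX-\tfrac23X\times dX\big).$$
On the support of $\kappa_j$ we have $\dot X=\dot c_j+\dot\phi_j$. Moreover $\dot\phi_j\perp\mathcal K$, and $\int\kappa_j=0$ by (12). So the first term vanishes.

The weighted estimates give $\dot\phi_{\pm k},\dot P_{\pm k}=O(2^{-k})$, while $c_{\pm k}=O(k)$. Here constants may depend on $S$ and $\varepsilon$. The boundary term therefore cancels the variation of the last two terms of $\mathcal E_k$, up to $O(k2^{-k})$.

The variation of the conformal structure contributes
$$-4\operatorname{Re}\int X_\zeta\cdot X_\zeta\;\partial_{\bar\zeta}V\,dA$$
on each half neck, where $V$ is the velocity of (3) and $dA$ is Euclidean area in $\zeta$. Since $\Phi$ is holomorphic on the necks, Stokes' theorem evaluates the contribution of the edge $e$ as
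$$4\pi\operatorname{Re}\Big(\varepsilon\dot a_eQ_e^++\varepsilon\dot{\bar b}_eQ_e^-+\frac{\dot t_e}{t_e}Q_e^0\Big)=-4\pi\varepsilon^4\langle\mathcal G_e,\dot q_e\rangle .$$
The equality uses (12).

Thus $d\mathcal E_k$ converges uniformly to $-4\pi\varepsilon^4\sum_{j\in S}\langle\mathcal G^j,dq^j\rangle$. A uniform limit of exact forms is exact, which proves the claim.

### Step 3: a zero of $\mathcal G$

We now restrict to symmetric configurations and use three properties of the Conley index [C]:

- it is constant along a continuous family of flows with a common isolating neighbourhood;
- the index of a product is the smash product of the indices;
- the empty set has trivial index.

There is $\nu>0$ such that every curve $q:\mathbb R\to N_j$ with $|\dot q+\nabla W_{n_j}(q)|\le\nu$ avoids $\partial N_j$. Otherwise the Arzelà–Ascoli theorem would give a full trajectory in $N_j$ through a boundary point. The number $\nu$ depends only on the finite list.

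Take $\varepsilon$ so small that the error in (13) is less than $\nu$. Then $\prod_{j\in S}N_j$ is isolating for every convex combination of $-(\mathcal G^j)_{j\in S}$ and $-(\nabla W_{n_j})_{j\in S}$. This choice of $\varepsilon$ does not depend on $S$.

By the Künneth formula the index is nontrivial. So the flow of $-(\mathcal G^j)_{j\in S}$ has a nonempty compact invariant set in $\prod_{j\in S}N_j$. By Step 2 it is a gradient flow, so that set contains a zero.

Now let $S$ exhaust $\mathbb Z$. The product $\prod_jN_j$ is compact. Each $\mathcal G^j$ is continuous for the product topology, since integrating the weighted derivative bounds along paths gives
$$|\mathcal G^j(q)-\mathcal G^j(\hat q)|\le C\sup_k2^{-|j-k|}|q^k-\hat q^k| .$$
A limit point of the zeros therefore satisfies $\mathcal G=0$.

### Step 4: geometry

Proposition 6 gives a CMC immersion. It is proper because $J_e=2e_3+o(1)$. By (13), $\nabla W_{n_j}(q^j)=o(1)$. Hence $q^j$ is within $o(1)$ of $K_j$, and summing the components of the gradient gives $\sum_{e\in E_j}q_e=o(1)$.

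The torque form $X\times*dX+|X|^2dX$ is closed. Its period on $\gamma_e$ is $2\pi\,x_e\times F_e+O(\varepsilon^4)$ for any $x_e\in X(\gamma_e)$. For $e\in E_j$ we have $x_e=c_j+(\varepsilon b_e,1)+O(\varepsilon^2\ell)$. The sum of these periods over $E_j$ is thus
$$-2\pi\varepsilon^2\,c_j\times e_3+o(\varepsilon^3).$$
This sum is independent of $j$, and $c_0=0$. So $c_j^h=o(\varepsilon)$ uniformly. Together with (11), this proves assertions 1 and 2. Assertion 3 is Lemma 8. ∎

## 5. Forks, and the proof of Theorem 1(b)

Call a vertex a *link* if it has one incoming and one outgoing edge. Call it a *fork* if it has three edges, all incoming or all outgoing. Consider a graph made of links and forks, with no two forks adjacent.

Prescribe real data $(\upsilon_e,\lambda_e)$ whose incoming and outgoing sums agree at each vertex. Take each $\upsilon_e$ near $0$ and each $\lambda_e$ near $1$ or $-2$, with values near $(1,-2,1)$ at every fork. Impose the symmetry $z\mapsto\bar z$, so that all parameters are real, and consider
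$$F_e=(\varepsilon^3\upsilon_e,\varepsilon^2\lambda_e),\qquad Q_e=0. \tag{14}$$
The model is
$$u_e=\upsilon_e,\qquad w_e=\lambda_e,\qquad t_e=\tfrac14\lambda_e^2,\qquad G_e^\pm=\mp\upsilon_e/\lambda_e .$$

At a link, $G^+=a$ and $G^-=b$. At a fork with $\lambda=(1,-2,1)$, the map
$$(x_i)\mapsto\Big(x_i+\sum_{k\ne i}\frac{\lambda_k}{x_i-x_k}\Big)$$
vanishes at $\sqrt{3/2}\,(1,0,-1)$. Its Jacobian matrix there is
$$\frac16\begin{pmatrix}13&-8&1\\4&-2&4\\1&-8&13\end{pmatrix},$$
which has determinant $2$. Lemma 7 therefore solves (14), continuously in the data, on a fixed neighbourhood of these values. By Proposition 6, it only remains to make the signed sum of the jumps around each cycle vanish.

An edge between two links has $b_e=-a_e=\upsilon_e/\lambda_e$ up to $o(1)$. Consider a directed path of $k$ edges whose interior vertices are links, with data $(\upsilon,\lambda)$. By (9), as $\varepsilon\to0$ and $k\to\infty$,
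$$\sum J_e=\Big(2k\varepsilon\big(\upsilon/\lambda+o(1)\big),\ \ 2k+4k\varepsilon^2\ell\big(\lambda+o(1)\big)\Big). \tag{15}$$
The horizontal component is real.

*Proof of Theorem 1(b).* The case $\omega<0$ is contained in Theorem 2. Let $\omega=\varepsilon^2$ and $k=\lfloor1/(6\varepsilon^2\ell)\rfloor$. Take two forks $A$ and $B$, together with:

- a path of $k$ edges from $A$ to $B$, with data $(\upsilon,\lambda)$;
- a path of $k+1$ edges from $A$ to $B$, with data $(-\upsilon,-1-\lambda)$;
- a ray leaving $A$ and a ray entering $B$, both with data $(0,1)$.

The graph has one cycle. By (15) its period is
$$\Big(2k\varepsilon\Big(\frac{\upsilon}{\lambda(1+\lambda)}+o(1)\Big),\ \ \frac43(\lambda-1)+o(1)\Big).$$
The Poincaré–Miranda theorem gives a zero in a small fixed square about $(\upsilon,\lambda)=(0,1)$. Proposition 6 and Lemma 8 give a properly immersed CMC surface of genus one with two ends asymptotic to $\mathfrak D_\omega$. ∎

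## 6. Proof of Theorem 1(a)

We replace one sphere by $\mathfrak D_\omega$, placed with its axis horizontal. Constants may now depend on $\omega$ and $m$.

### 6.1. Linear theory on $\mathfrak D_\omega$

On $M=\mathbb R\times S^1$ let
$$\tilde\sigma=(\eta(s),\ \rho(s)\cos\theta,\ \rho(s)\sin\theta),\qquad \eta(0)=0,\quad \rho(0)=\rho_0=\max\rho .$$
Let $\tilde L$ be the linearization of $\mathcal H$ at $\tilde\sigma$. Throughout this section everything is equivariant under the group $\mathsf H$ generated by the three coordinate reflections. Fix a smooth odd function $\chi_1(s)$, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$.

**Lemma 9.** *Let $-\frac34<\omega<\frac14$, $\omega\neq0$, and let $\beta\in(0,1)$ be small. Then*
$$(\psi,\alpha)\mapsto\tilde L(\psi+\alpha\chi_1\tilde\sigma_s)$$
*is an isomorphism from $\{\psi:\ d\psi\in e^{-\beta|s|}W^{1,3/2}(M)\}\times\mathbb R$ onto $e^{-\beta|s|}L^{3/2}(M)$, both restricted to equivariant fields.*

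*Proof.* Decompose into Fourier modes $j$ for the rotations about the axis, using the frame $e_1,e_r,e_\theta$. Since $\mathsf H$ contains the rotation by $\pi$, only even $j$ occur. Equivariance also excludes nonzero constant fields.

*The mode $j=0$.* Write $\psi+\alpha\chi_1\tilde\sigma_s=g\,e_1+f\,e_r$, with $g$ odd and $f$ even. The equations are
$$(\dot g-2\rho f)^{\displaystyle\cdot}=k_1,\qquad \ddot f-f+2\dot\eta f+2\rho\dot g=k_2 .$$
The quantity $\dot g-2\rho f$ must decay, so it equals $-\int_s^\infty k_1$. Thus
$$\ddot f+(6\rho^2+2\omega-1)f=k_2+2\rho\int_s^\infty k_1 .$$
The homogeneous equation has the periodic solution $\dot\rho$, so its monodromy is unipotent. Variation of constants gives exactly one solution $f_0\in e^{-\beta s}W^{2,3/2}(0,\infty)$. On $s\ge0$ we must have $f=f_0+\alpha\dot\rho$. The condition $\dot f(0)=0$ determines $\alpha$, because $\ddot\rho(0)\ne0$. Finally $g$ is determined by $g(0)=0$.

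*The modes $|j|\ge2$.* Here the Cartesian components of $\psi$ have mean zero on each circle, so $d\psi$ controls $\psi$. On the sum of the modes with $|j|$ large, $\tilde L$ is a small perturbation of the Laplacian, which is invertible there.

Each remaining mode is a periodic system of ordinary differential equations. If it has no nonzero bounded solution, it has an exponential dichotomy, and is invertible for small $\beta$. It therefore suffices to show that a bounded real solution $\psi$ in the modes $\pm j$ vanishes.

We use $(*)$. Bounded holomorphic functions on $M$ are constant, so the linearized Hopf differential of $\psi$ vanishes. The Fourier coefficient $n(s)$ of the normal part then solves the Jacobi equation
$$\ddot n+\mathcal Vn=j^2n,\qquad \mathcal V=2(\rho^2+\omega^2/\rho^2).$$
There is a positive periodic function $\varphi$ with $\ddot\varphi+\mathcal V\varphi<4\varphi$:

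- For $\omega>0$ take $\varphi=1$, since $\mathcal V\le2-4\omega$.
- For $\omega<0$ take $\varphi=\rho-\omega/\rho$. It satisfies $\ddot\varphi+\mathcal V\varphi=(1-4\omega)\varphi$, and $1-4\omega<4$.

The maximum principle for the bounded function $n/\varphi$ gives $n=0$. So $\psi$ comes from a bounded conformal vector field on $M$. Such a field is constant and lies in mode $0$. Hence $\psi=0$. ∎

### 6.2. A Delaunay vertex

We allow one special link $o$, fixed by $\mathsf H$, with $S_o=M$. Identify $M$ conformally with $S^2\setminus\{\pm e_1\}$ by
$$(s,\theta)\mapsto(\tanh s,\ \operatorname{sech}s\cos\theta,\ \operatorname{sech}s\sin\theta).$$
The supports of $\chi(z)$ and $\chi(y)$ lie in $|s|<2$. By symmetry the two holes are centred exactly at the poles. We make three changes at $o$.

1. Replace $\sigma$ by $\tilde\sigma_\alpha(s,\theta)=\tilde\sigma(s+\alpha\chi_1(s),\theta)$. The unknown $\alpha$ replaces $\kappa_o$, and the condition $\phi_o\perp\mathcal K$ is dropped.
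2. Use the node coordinates $\zeta=\rho_0z$ and $\xi=\rho_0\bar y$. Since $\dot\eta(0)=\rho_0$, near the two poles we have $\tilde\sigma=(\zeta,-\rho_0)+O(|\zeta|^2)$ and $\tilde\sigma=(\bar\xi,\rho_0)+O(|\xi|^2)$.
3. Keep the previous norms on $|s|\le3$, and use those of Lemma 9 on $|s|\ge2$.

We check that the earlier results remain valid.

*Lemma 3.* Use Lemma 9 in place of (2). The decomposition $\phi_o=\psi_o+\sum h_D$ still holds. Indeed, Poisson's equation on $M$, with a source in $e^{-\beta|s|}L^{3/2}$ of integral zero, has a solution in the space of Lemma 9, and bounded harmonic functions extend over $\pm e_1$. The functions $h_D$ are smooth at $\pm e_1$, so $|dh_D|\le C\varepsilon e^{-|s|}|h_D|$ on the ends. As $\beta<1$, (7) holds in the new norms. The rest of the proof is unchanged.

*Proposition 4.* The form $\mathcal H(\tilde\sigma_\alpha)$ is supported in $2\le|s|\le3$, and its $\alpha$-derivative at $0$ is $\tilde L(\chi_1\tilde\sigma_s)$. The remaining new terms in (8) are smooth and of size $O(\alpha^2+|\alpha|\,\|\phi\|_o)$. So the same contraction argument applies.

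*Proposition 5.* By change 2, the vectors $T^\pm$ have the same values as before. The only difference is that the constant $2$ in $J_e^3$ becomes $1+\rho_0$ for the two edges at $o$.

*Proposition 6.* There is no $\kappa_o$ to remove. The differential $\Phi$ decays on the ends of $M$, so it has at most simple poles at $\pm e_1$. Invariance under $\theta\mapsto\theta+\pi$ excludes simple poles. The proof that $\Phi=0$ then applies on the compactified sphere.

On the ends of $M$, we have $X=\tilde\sigma(s\pm\alpha,\theta)+\phi_o$. By elliptic regularity, $d\phi_o$ and its derivatives are $O(\varepsilon^2e^{-\beta|s|})$. So the two ends are immersed and exponentially asymptotic to translates of $\tilde\sigma(M)$, a copy of $\mathfrak D_\omega$.

### 6.3. Closing the periods

Let
$$k=\Big\lfloor\frac{1+\rho_0}{12(m-1)\varepsilon^2\ell}\Big\rfloor .$$
Take the vertex $o$ and forks $A_i,B_i$ for $1\le i\le m-1$, joined by the following directed paths:

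- two paths $\Pi_i^\pm$ of $2k$ edges from $A_i$ to $B_i$, with data $(\pm\upsilon_i,\lambda)$;
- for $i\le m-2$, a path of $2k$ edges from $A_i$ to $B_{i+1}$, with data $(0,-2\lambda)$;
- paths of $k+1$ edges from $o$ to $B_1$ and from $A_{m-1}$ to $o$, with data $(0,-2\lambda)$.

At both of its forks, $\Pi_i^\pm$ takes the position near $\pm\sqrt{3/2}$. The graph is finite and has first Betti number $m$.

The group $\mathsf H$ acts on it. The reflection in $x_2$ acts trivially. The reflection in $x_1$ exchanges $\Pi_i^+$ with $\Pi_i^-$. The reflection in $x_3$ fixes $o$, exchanges $A_i$ with $B_{m-i}$, and sends $\Pi_i^\pm$ to $\Pi_{m-i}^\pm$. We require $\upsilon_{m-i}=-\upsilon_i$, so the data are invariant. The model of (14) is equivariant and nondegenerate. As in §5, we solve (14) among invariant parameters, for $\upsilon_i$ near $0$ and $\lambda$ near $1$.

Let $I_i\in\mathbb R$ be the horizontal part of $\sum_{e\in\Pi_i^+}J_e$. By symmetry:

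- the cycle $\Pi_i^+-\Pi_i^-$ has period $(2I_i,0)$;
- $I_{m-i}=-I_i$;
- the edges outside the paths $\Pi_i^\pm$ have vertical jumps.

One more cycle completes a basis. It starts at $o$, follows the paths with data $(0,-2\lambda)$ forwards, and follows each $\Pi_i^+$ backwards. Let $I$ be its vertical period. All periods vanish as soon as $I=0$ and $I_i=0$ for $1\le i<m/2$.

By (15) and the correction at $o$,
$$\frac{I_i}{4k\varepsilon}=\frac{\upsilon_i}\lambda+o(1),$$
$$I=2+2\rho_0-24(m-1)k\varepsilon^2\ell\,\big(\lambda+o(1)\big)=2(1+\rho_0)(1-\lambda)+o(1).$$
The Poincaré–Miranda theorem, in the variables $\lambda$ and $(\upsilon_i)_{i<m/2}$, gives a common zero.

Proposition 6 now yields a CMC immersion of genus $m$ for every small $\varepsilon$. Its only ends are the two ends of $M$, so it is proper and has the required asymptotics.

On each of these surfaces the lengths of noncontractible loops have a positive lower bound. The waists are noncontractible and have length $O(\varepsilon^2)$. Letting $\varepsilon\to0$ therefore gives infinitely many congruence classes. ∎

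**Remark.** If $o$ is an ordinary sphere, §6.3 applies with $\rho_0=1$ and gives closed CMC surfaces of every genus $m\ge2$. Their existence is due to Kapouleas [K2, K3], whose genus two examples use Wente tori. Here genus two is obtained from spheres and catenoidal necks alone.
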